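# Uniqueness and nondegeneracy in convex domains of every dimension: power-concave Lane–Emden solutions and the logarithmic equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^N$, $N\ge3$, be any bounded convex domain, and let $1<p<\frac{N+2}{N-2}$. We prove that the Dirichlet problem for $-\Delta u=u^p$ has exactly one positive solution for which $u^{-(p-1)/2}$ is convex. This solution is nondegenerate and has Morse index one. Consequently, the branch of positive solutions issuing from $p=1$ crosses the whole subcritical range without turning or bifurcating. The proof rests on a new Bochner-type identity for the linearized equation. For $-\Delta u=u\log u^2$ we prove uniqueness among all positive solutions, in every bounded convex domain of every dimension.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^N$ is bounded, open and convex. No smoothness or symmetry is assumed. Solutions are understood to lie in $C^2(\Omega)\cap C(\overline\Omega)$, and they then belong to $H^1_0(\Omega)$. We study
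$$-\Delta u=u^p,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$

Chen, Chen and Deng [7] recently studied the Morse index and nondegeneracy of least-energy solutions of the planar Choquard equation for large $p$. Up to scaling, (1.1) is that equation with Riesz exponent zero. Their model is [10], where such spectral information is used to attack Dancer's conjecture [9]: *on a convex domain, (1.1) has at most one solution.* Here we obtain the spectral information for (1.1) in all dimensions and outside any asymptotic regime.

**Previous results.** Call a solution *power-concave* if $u^{-(p-1)/2}$ is convex.

- For $N=2$, Lin [18] proved that the least-energy solution is unique, nondegenerate and power-concave. Uniqueness among all solutions was proved for large $p$ in [10]. It was very recently proved for all $p>1$ by Chen, Luo, Peng, Zhong and Zhou [6] for smooth convex domains, and by Bartolucci, Cosentino, Dutta and Thizy [3] for all convex domains. The arguments of [3, 6, 18] use nodal lines or complex analysis and are specific to the plane.
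- For $N\ge3$ the conjecture is open [6, Remark 1.2]. Apart from the ball, the results known to me are perturbative. They treat $p$ near $1$ [8], domains near a ball [21], or $p$ near the critical exponent (see [14]). Lee and Vázquez [17] constructed a power-concave solution. To my knowledge, its uniqueness, nondegeneracy and Morse index were unknown.

**Theorem 1.** *Let $N\ge3$ and $1<p<p_S:=\frac{N+2}{N-2}$.*

*(a) Problem (1.1) has exactly one power-concave solution $u_p$.*

*(b) The Dirichlet operator $-\Delta-pu_p^{p-1}$ has exactly one negative eigenvalue and has trivial kernel.*

*(c) The map $p\mapsto u_p\in C(\overline\Omega)$ is $C^1$. Its graph is a connected component of the set of all pairs $(p,u)$ solving (1.1) with $1<p<p_S$, and it contains every solution with $p$ close to $1$.*

For the logarithmic nonlinearity no concavity assumption is needed.

**Theorem 2.** *For every $N\ge1$, the problem*
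$$-\Delta u=u\log u^2,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega \tag{1.2}$$
*has exactly one solution. It satisfies $\nabla^2(-\log u)\ge I$.*

Gallo, Mosconi and Squassina constructed a log-concave solution of (1.2). They left uniqueness open, even among ground states [11, Remark 1.6].

**What is not proved.** Theorem 1 does not settle Dancer's conjecture for $N\ge3$, and I do not prove that $u_p$ has least energy. The theorem shows that, in the subcritical range, the conjecture is equivalent to the power-concavity of all solutions. It also shows that no counterexample can bifurcate from the known branch.

**Method.** We compare the linearized operator with a second operator $\mathcal H$, a functional analogue of Hilbert's operator in Brunn–Minkowski theory. Bochner formulas for Hilbert's operator appear in [15, 20], and Lemma 6 below is the dimensional Brascamp–Lieb inequality of [4, 19]. The new ingredients are the identity (3.7), which couples the two operators, and the resolvent estimate of Lemma 5. We also use the convex-envelope idea of [1] and, for Theorem 2, the Bakry–Émery argument [2].

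## 2. Setting

In Sections 2–6, $N\ge3$, $1<p<p_S$, and $u$ is an arbitrary power-concave solution. Put
$$n=\frac{2(p+1)}{p-1}>N,\qquad \kappa=n+1-N,\qquad w=\tfrac12\sqrt{n(n-2)}\;u^{-(p-1)/2}.$$
Then $w$ is smooth and convex, tends to $+\infty$ at $\partial\Omega$, and solves
$$w\Delta w=\tfrac n2\,(1+|\nabla w|^2). \tag{2.1}$$

The map $\nabla w$ is onto $\mathbb R^N$, so $\nabla^2w$ is invertible somewhere, by Sard's theorem. The constant rank theorem [16] states that a convex solution of $\Delta w=B(w,\nabla w)>0$ has a Hessian of constant rank if $1/B$ is convex in its first argument. Hence $\nabla^2w>0$ in $\Omega$.

We sum over repeated indices and write
$$y=\nabla w,\qquad M=w\nabla^2w,\qquad \beta=\operatorname{tr}M=\tfrac n2(1+|y|^2),\qquad \Theta=y\cdot M^{-1}y,$$
$$D_i=w\,\partial_i,\qquad \operatorname{Div}V=D_iV_i-(n-1)\,y\cdot V,\qquad L=\operatorname{Div}D .$$
Let $\langle\cdot\rangle$ denote the average with respect to $w^{-n}dx$, and let $L^2$ refer to this probability measure. If $h$ or $V$ has compact support, then $\langle h\operatorname{Div}V\rangle=-\langle Dh\cdot V\rangle$. Set
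$$E(g,h)=\langle Dg\cdot Dh\rangle,\qquad Q(g,h)=E(g,h)-n\langle gh\rangle .$$
We abbreviate $Q(h)=Q(h,h)$, and likewise for other bilinear forms.

For $h\in C_c^\infty(\Omega)$ we have $\int|\nabla(uh)|^2=\int u^2|\nabla h|^2+\int u^{p+1}h^2$. Thus
$$\mathcal V=\{h: uh\in H_0^1(\Omega)\}$$
is the completion of $C_c^\infty$ for the norm $(E(h)+\langle h^2\rangle)^{1/2}$, and it embeds compactly in $L^2$. Moreover, $\int\big(|\nabla(uh)|^2-pu^{p+1}h^2\big)$ is a fixed positive multiple of $Q(h)$.

Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $-L$ with form domain $\mathcal V$. Assertion (b) of Theorem 1, for the solution $u$, is then equivalent to
$$\lambda_1>n. \tag{2.2}$$

Let $C_{ijl}=w^2\partial_{ijl}w$ and $q=nMy-\beta y$. Direct differentiation gives
$$D_iy_j=M_{ij},\quad [D_i,D_j]=y_iD_j-y_jD_i,\quad D_lM_{ij}=C_{ijl}+y_lM_{ij},\quad C_{iil}=q_l, \tag{2.3}$$
$$(L+n)(\theta/w)=w\Delta\theta-n\,y\cdot\nabla\theta+\theta\,\Delta w \quad\text{for smooth }\theta. \tag{2.4}$$
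Let $\varphi$ be the positive multiple of $1/w$ with $\langle\varphi^2\rangle=1$, and let $K=M/w^2$. Differentiating (2.1) once and twice and using (2.4), we obtain
$$(L+n)\varphi=\beta\varphi,\qquad (L+n)\frac yw=0,\qquad (L+n)K=\frac{nM^2-qy^T-yq^T}{w^2}. \tag{2.5}$$

Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Put $\chi_j=\chi(y/j)$ and $\Omega_j=\{j\le|y|\le2j\}$.

**Lemma 3.**

*(a) Both $|y|$ and $\beta\varphi$ tend to $\infty$ at $\partial\Omega$. Also $|DM|\le C\beta^{3/2}$.*

*(b) A smooth function $h$ lies in $\mathcal V$ if and only if $E(h)+\langle\beta h^2\rangle<\infty$. In that case $\chi_jh\to h$ in $\mathcal V$. In particular $1,\varphi\in\mathcal V$.*

*(c) A bounded, nonnegative, locally Lipschitz function $h$ with $Lh\ge0$ weakly is constant.*

*Proof.* (a) Convexity gives $|y|\ge(w-\min w)/\operatorname{diam}\Omega$, which proves the first claim.

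Let $\varrho=w/\sqrt\beta$. Since $0<M\le\beta I$, we have $|\nabla\varrho|\le C$, $|\nabla w|\le Cw/\varrho$ and $|\nabla^2w|\le w/\varrho^2$. So for a small fixed $c$, the functions $w$ and $\varrho$ are comparable on $B(x,c\varrho(x))$ to their values at $x$. In particular this ball lies in $\Omega$. Schauder estimates for (2.1), rescaled to this ball, give $|\nabla^3w|\le Cw/\varrho^3$. The bound on $DM$ follows.

(b) We have $2\operatorname{Div}y=n-(n-2)|y|^2$. Hence, for $h\in C_c^\infty$,
$$\langle h^2((n-2)|y|^2-n)\rangle=4\langle h\,y\cdot Dh\rangle .$$
This gives $\langle\beta h^2\rangle\le C(E(h)+\langle h^2\rangle)$ on $\mathcal V$. The converse and the convergence follow from $\chi_j\in C_c^\infty(\Omega)$ and $|D\chi_j|\le C\sqrt\beta\,\mathbf 1_{\Omega_j}$. Finally, $1\in\mathcal V$ because $u\in H_0^1$, and $\varphi$ is bounded with $D\varphi=-\varphi y$.

(c) Caccioppoli's inequality gives $\langle\chi_j^2|Dh|^2\rangle\le4\langle h^2|D\chi_j|^2\rangle\to0$. ∎

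We shall use the constants
$$b=\langle\beta\varphi^2\rangle,\qquad r=\langle\varphi\rangle^2\le1,\qquad \sigma=\langle\varphi^2(|y|^2+\beta\Theta)\rangle,$$
and the continuous functional $\ell(h)=\langle\beta\varphi h\rangle=-Q(\varphi,h)$ on $\mathcal V$. Since $b=\frac n2(1+E(\varphi))$ and also $b=-Q(\varphi)=n-E(\varphi)$,
$$b=\frac{n(n+1)}{n+2},\qquad E(\varphi)=\frac b{n+1}. \tag{2.6}$$

## 3. The main identity

To a smooth function $g$ we associate
$$\theta=wg,\qquad \xi=(\nabla^2w)^{-1}\nabla\theta,\qquad z=\xi/w,\qquad s=y\cdot z-g,\qquad X_{ij}=\partial_j\xi_i-s\delta_{ij},$$
$$t=\operatorname{tr}X,\qquad a=X^Ty,\qquad T=\operatorname{tr}(MX),\qquad A=\operatorname{tr}(X^TMX)\ge0.$$
The tensor $X$ vanishes when $\theta$ is an infinitesimal translation or dilation of $w$. We also define
$$f=\mathcal Hg:=-w^{n+1}\operatorname{div}(w^{-n-1}\xi)-g=ng-t+\kappa s,\qquad U=t-\kappa s=ng-f .$$

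**Pointwise formulas.** Differentiating $\nabla^2w\,\xi=\nabla\theta$ shows that $MX$ is symmetric. Differentiating $ws=y\cdot\xi-\theta$ gives $Ds=a$. The definitions then give
$$Mz=Dg+gy,\qquad X_{ij}=D_jz_i+z_iy_j-s\delta_{ij},\qquad \operatorname{Div}z=s-f, \tag{3.1}$$
$$D_lX_{ij}-D_jX_{il}=a_j\delta_{il}-a_l\delta_{ij}. \tag{3.2}$$
Put $d_j=D_iX_{ij}$. Taking a trace in (3.2) gives $d=Dt+(N-1)a$, so $d-na=DU$.

By (2.3) and (3.1),
$$\operatorname{Div}(Mz)=My\cdot z-\beta g+T,\qquad \operatorname{Div}(gy)=My\cdot z+(\beta-n|y|^2)g.$$
Subtracting, we get
$$(L+n)g=T. \tag{3.3}$$
The matrix $X$ has real eigenvalues, so Cauchy–Schwarz gives
$$T^2\le\beta A,\qquad |a|^2\le\Theta A,\qquad t^2\le N\operatorname{tr}X^2. \tag{3.4}$$

**Proposition 4.** *Let $g\in C_c^\infty(\Omega)$. Then $\langle s\rangle=\langle f\rangle$, and*
$$\langle\operatorname{tr}X^2\rangle+\kappa\langle s^2\rangle=\langle f^2\rangle-n\langle fg\rangle, \tag{3.5}$$
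$$2\langle A\rangle=\langle T((n+2)g-2f)\rangle-n\langle gU\rangle. \tag{3.6}$$
*Moreover, for the tensor $W$ defined in the proof,*
$$Q(f)=2nQ(g)+\kappa Q(s)+2(n-1)\langle A\rangle+\langle|W|^2\rangle, \tag{3.7}$$
$$\langle|W|^2\rangle\ge2\ell(g)^2/\sigma,\qquad \langle A\rangle\ge\ell(g)^2/b. \tag{3.8}$$

*Proof.* The equality of means follows from (3.1).

*Step 1: (3.5) and (3.6).* For any smooth matrix field $P$, (3.1) and integration by parts give
$$\langle\operatorname{tr}(PX)\rangle=\langle z_i(ny_jP_{ji}-D_jP_{ji})-s\operatorname{tr}P\rangle .$$
For $P=X$ the right side equals
$$\langle-z\cdot DU-st\rangle=\langle U(s-f)-s(U+\kappa s)\rangle.$$
This is (3.5).

Next, (2.3) and (3.2) give
$$D_j(MX)_{ji}=\big((n+1)MXy-Ma+DT-Ty\big)_i-C_{ijl}X_{lj},$$
$$D_j(XM)_{ji}=(Md+Ma)_i+C_{ijl}X_{jl}.$$
Taking $P=MX+XM$, we find
$$2\langle A\rangle=\langle-Mz\cdot Xy-Mz\cdot DU-z\cdot DT+T\,y\cdot z-2sT\rangle .$$
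Since $\operatorname{Div}(Xy)=y\cdot DU+T+a\cdot y$, we have $-\langle Mz\cdot Xy\rangle=\langle g\,y\cdot DU+gT\rangle$. Also $-\langle z\cdot DT\rangle=\langle T(s-f)\rangle$ and $y\cdot z=s+g$. Hence
$$2\langle A\rangle=\langle T(2g-f)\rangle-E(g,U).$$
By (3.3), this is (3.6).

*Step 2: the tensor $W$.* Call a matrix $P$ *$M$-symmetric* if $MP$ is symmetric, that is, if $P$ is self-adjoint for the scalar product defined by $M$. On $N$-tuples of such matrices, $(P,P')=\operatorname{tr}(P_lP'_l)$ is a scalar product. We denote its norm by $|\cdot|$.

For any vector $v$, the following matrices are $M$-symmetric:
$$\Gamma_l=K^{-1}D_lK,\qquad Y_l=D_l(XK^{-1})K=D_lX-X\Gamma_l,\qquad Z_l(v)=e_lv^T+M^{-1}v\,e_l^TM .$$
Define
$$W=Y-Z(a),\qquad V_i=D_lX_{il}-(n-1)(Xy)_i .$$
For every $M$-symmetric tuple $P$ we have $(P,Z(v))=2\,v\cdot P_le_l$. Also
$$Z_l(v)e_l=v+\beta M^{-1}v,\qquad \Gamma_le_l=(n-1)y-\beta M^{-1}y,\qquad Y_le_l=V+\beta M^{-1}a,$$
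where we used (2.3) and $XM^{-1}=M^{-1}X^T$. Therefore
$$W_le_l=V-a,\qquad |W|^2=|Y|^2-4a\cdot V+2|a|^2-2\beta\,a\cdot M^{-1}a. \tag{3.9}$$

The commutator of two $M$-symmetric matrices is skew-adjoint, so its product with $Y_l$ has trace zero. Thus
$$|Y|^2=\operatorname{tr}\big((D_lX-\Gamma_lX)(D_lX-X\Gamma_l)\big).$$
Since $\operatorname{Div}\Gamma=K^{-1}LK-\Gamma_l\Gamma_l$, it follows that
$$|Y|^2+\operatorname{Div}\big(\operatorname{tr}(\Gamma X^2)\big)=\operatorname{tr}(D_lX\,D_lX)+\operatorname{tr}\big(K^{-1}(LK)X^2\big).$$
By (2.5), the last term equals $nA-n\operatorname{tr}X^2-2n\,a\cdot Xy+2\beta\,a\cdot M^{-1}a$. When we insert this in (3.9), the terms containing $M^{-1}$ cancel:
$$\langle|W|^2\rangle=\big\langle\operatorname{tr}(D_lXD_lX)+nA-n\operatorname{tr}X^2-2n\,a\cdot Xy-4a\cdot V+2|a|^2\big\rangle. \tag{3.10}$$

*Step 3: (3.7).* Applying (3.2) to each factor gives
$$\operatorname{tr}(D_lXD_lX)=D_jX_{il}\,D_iX_{jl}+2a\cdot V+2(n-1)a\cdot Xy-2a\cdot d+(N-1)|a|^2 .$$
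Every vector field $v$ satisfies
$$\partial_jv_i\,\partial_iv_j-(\operatorname{div}v)^2=\partial_{ij}(v_iv_j)-2\operatorname{div}(v\operatorname{div}v).$$
Integrate this against $w^{2-n}$, with $v=Xe_l$, and sum over $l$. The result is
$$\langle D_jX_{il}\,D_iX_{jl}\rangle=\big\langle|d|^2+(n-2)\big((n-1)|a|^2-A-2a\cdot d\big)\big\rangle .$$
Since $a=Ds$, we have $D_la_i=D_ia_l+y_la_i-y_ia_l$. Hence
$$\langle a\cdot V\rangle=-\langle X_{il}D_la_i\rangle=\langle a\cdot d-(n-2)|a|^2-a\cdot Xy\rangle .$$
Substituting these formulas in (3.10) gives
$$\begin{aligned}\langle|W|^2\rangle&=\big\langle|d|^2-2n\,a\cdot d+(n^2-\kappa)|a|^2+2A-n\operatorname{tr}X^2\big\rangle\\&=E(U)-\kappa E(s)+2\langle A\rangle-n\langle\operatorname{tr}X^2\rangle\\&=Q(U)-\kappa Q(s)+2\langle A\rangle+n^2\langle gU\rangle,\end{aligned}$$
where the last line uses (3.5). By (3.3) and (3.6),
$$n\langle gU\rangle=2Q(f,g)-(n+2)Q(g)-2\langle A\rangle.$$
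Expanding $Q(U)=Q(ng-f)$ now yields (3.7).

*Step 4: (3.8).* By (3.3), $\langle\varphi T\rangle=\ell(g)$. So the bound on $\langle A\rangle$ follows from (3.4). By (3.9) and $D_l(\varphi y_i)=\varphi(M_{il}-y_iy_l)$,
$$\langle\varphi\,(W,Z(y))\rangle=2\langle\varphi\,y\cdot(V-a)\rangle=-2\langle\varphi T\rangle=-2\ell(g).$$
Since $\langle\varphi^2|Z(y)|^2\rangle=2\sigma$, Cauchy–Schwarz gives the bound on $W$. ∎

## 4. A resolvent estimate

The term $2nQ(g)$ in (3.7) can be negative. To compensate for it by (3.8), we must compare $\sigma$ with $b$. Let $\varphi_i$ be the coefficients of $\varphi$ in an orthonormal eigenbasis of $-L$.

**Lemma 5.** *We have $\Theta\le3$, and*
$$\langle\Theta\rangle\le3-\frac{2nr}b,\qquad \sigma-b\le\sum_i\frac{\lambda_i(n-\lambda_i)}{n+\lambda_i}\,\varphi_i^2 . \tag{4.1}$$

*Proof.* For a vector field $\zeta$ and $\xi=K^{-1}\zeta$, differentiation gives
$$L(\zeta\cdot K^{-1}\zeta)=2\xi\cdot L\zeta-\xi\cdot(LK)\xi+2\,KD_l\xi\cdot D_l\xi. \tag{4.2}$$
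Take $\zeta=y/w$. Then $\zeta\cdot K^{-1}\zeta=\Theta$, and $\xi$ is the field associated with $g=1$ in Section 3. For this $g$ we have $s=\Theta-1$, $a=D\Theta$ and $T=n$. By (2.5),
$$L\Theta=-n\Theta-n|y|^2+2\Theta(n|y|^2-\beta\Theta)+2(A+2ns+\beta s^2)=n(\Theta-3)+2A .$$
By (3.4), $A\ge n^2/\beta$ and $\Theta A\ge|D\Theta|^2$.

The second bound gives $L(-1/\Theta)>0$ on $\{\Theta>3\}$. So $(\frac13-\frac1\Theta)_+$ is constant by Lemma 3(c). It vanishes near the minimum point of $w$. Thus $\Theta\le3$.

Let $R=(n-L)^{-1}$. It has a symmetric nonnegative kernel, and $R1=1/n$. The bounded function $h=\Theta-3+2R(n^2/\beta)$ satisfies $Lh\ge nh$. By Lemma 3(c), $h_+$ is constant, and hence zero. So
$$\Theta\le3-2R(n^2/\beta).$$
Averaging and using $r\le b\langle1/\beta\rangle$ gives the first inequality in (4.1).

For $F,G\ge0$, symmetry of the kernel and the arithmetic–geometric mean inequality give
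$$\langle F\,RG\rangle\ge\langle\sqrt{FG}\,R\sqrt{FG}\rangle.$$
With $F=\beta\varphi^2$ and $G=n^2/\beta$ we obtain $\langle\beta\varphi^2\Theta\rangle\le3b-2n^2\langle\varphi R\varphi\rangle$. Since $\langle\varphi^2|y|^2\rangle=E(\varphi)=n-b$,
$$\sigma-b\le\sum_i\Big(2n-\lambda_i-\frac{2n^2}{n+\lambda_i}\Big)\varphi_i^2 .$$
This is the second inequality. ∎

## 5. The operator $\mathcal H$

Under $g\mapsto wg$, the operator $\mathcal H+1$ becomes the nonnegative weighted Laplacian for the metric $\nabla^2w/w$ and the measure $w^{-n-2}dx$. This metric is complete, because $\beta$ is proper and
$$M^{-1}D\sqrt\beta\cdot D\sqrt\beta=\frac{n^2\,My\cdot y}{4\beta}\le\frac n2\,\beta. \tag{5.1}$$
On a complete weighted manifold the Laplacian is essentially self-adjoint on $C_c^\infty$, and $C_c^\infty$ is dense in $W^{1,2}$ [13, Chapter 11].

Hence $\mathcal H$ is essentially self-adjoint in $L^2$. Its form is $\mathfrak h(g)=\langle Mz\cdot z\rangle-\langle g^2\rangle$, and its form domain consists of all $g\in L^2\cap H^1_{\rm loc}$ for which this is finite. Its lowest eigenvalue is $-1$, with eigenspace $\mathbb R\varphi$. Put
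$$\mathfrak d(g,h)=\mathfrak h(g,h)-n\langle gh\rangle .$$

**Lemma 6.** *Let $h$ be in the form domain. If $\langle h\varphi\rangle=0$ or $\langle h\rangle=0$, then $\mathfrak d(h)\ge0$. In particular, $\mathcal H$ is invertible.*

*Proof.* By (3.4), $\operatorname{tr}X^2+\kappa s^2\ge U^2/(n+1)$. So (3.5) gives $\langle(\mathcal Hg-ng)(\mathcal Hg+g)\rangle\ge0$ on $C_c^\infty$, and therefore on the domain of $\mathcal H$. Thus the spectrum avoids $(-1,n)$, which proves the first case.

For $g_*=(x\cdot y-w)/w\in L^2$ we have $\xi=x$, $s=1$ and $X=0$. So $g_*$ is in the domain, and $\mathcal Hg_*=ng_*+\kappa$. Hence $\mathfrak d(g_*,h)=\kappa\langle h\rangle$. Integration by parts gives $\langle g_*\rangle=N/n-1<0$, so $\mathfrak d(g_*)<0$. By the first case, $\mathfrak d$ is not negative definite on any plane. The second case follows. ∎

**Lemma 7.** *We have $r\ge\frac{n+1}{n+2}$. Let $g$ be in the domain of $\mathcal H$, with $\langle\mathcal Hg\rangle=0$. Put*
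$$m=\langle g\rangle,\qquad \gamma=m/\langle\varphi\rangle,\qquad g^\circ=g-m,\qquad g'=g-\gamma\varphi .$$
*Then*
$$2\langle g'^2\rangle+(n-2)\langle(g^\circ)^2\rangle\le\mathfrak h(g)+\frac{2m^2}{n+1}. \tag{5.2}$$

*Proof.* Put $\varphi^\circ=\varphi-\langle\varphi\rangle$, $\rho=(n+2)r-(n+1)$ and $\eta=\mathfrak h(1)=\langle\Theta\rangle-1$. By (4.1) and (2.6), $\eta\le-2\rho/(n+1)$. By Lemma 6 and $\mathcal H\varphi=-\varphi$,
$$0\le\mathfrak d(\varphi^\circ)=\rho+r\eta\le\rho\Big(1-\frac{2r}{n+1}\Big).$$
Hence $\rho\ge0$ and $\eta\le0$.

Since $\mathfrak h(g,1)=0$,
$$\mathfrak d(g^\circ)=\mathfrak h(g)+m^2\eta-n\langle(g^\circ)^2\rangle,\qquad \gamma\,\mathfrak d(g^\circ,\varphi^\circ)=m^2\eta-(n+1)\gamma\langle g^\circ\varphi^\circ\rangle .$$
Apply Lemma 6 to $g^\circ-\frac{2\gamma}{n+1}\varphi^\circ$. This gives
$$0\le\mathfrak h(g)-n\langle(g^\circ)^2\rangle+4\gamma\langle g^\circ\varphi^\circ\rangle+\frac{4\gamma^2\rho}{(n+1)^2}+m^2\eta\Big(\frac{n-1}{n+1}\Big)^2 .$$
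The last term is nonpositive. Now expand $g'=g^\circ-\gamma\varphi^\circ$, and use $\langle(\varphi^\circ)^2\rangle=1-r$ together with
$$2(1-r)+\frac{4\rho}{(n+1)^2}\le2(1-r)+\frac{2\rho}{n+1}=\frac{2r}{n+1}.$$
Since $\gamma^2r=m^2$, we obtain (5.2). ∎

The next lemma lets us use Proposition 4 without any regularity of $\partial\Omega$.

**Lemma 8.** *Let $f\in\mathcal V$ be smooth and let $g=\mathcal H^{-1}f$. Then $g$ is smooth and belongs to $\mathcal V$. Moreover, $g_j=\chi_jg\to g$ and $f_j=\mathcal Hg_j\to f$ in $\mathcal V$.*

*Proof.* Smoothness is interior elliptic regularity. Let $\omega=\min(\sqrt\beta,j)$. Testing $\mathcal Hg=f$ with $\omega^2g$ and using (5.1), we get
$$\mathfrak h(\omega g)\le\langle\omega^2fg\rangle+\tfrac n2\langle\omega^2g^2\rangle .$$
By Lemma 6,
$$\mathfrak h(\omega g)\ge n\langle\omega^2g^2\rangle-(n+1)\langle\omega g\varphi\rangle^2\ge n\langle\omega^2g^2\rangle-(n+1)b\langle g^2\rangle .$$
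Since $\langle\beta f^2\rangle<\infty$, both $\langle\omega^2g^2\rangle$ and $\mathfrak h(\omega g)$ are bounded independently of $j$. Thus $\langle\beta g^2\rangle$ and $\langle\beta Mz\cdot z\rangle$ are finite.

Now $\nabla\theta=Dg+gy=Mz$ and $|Mz|^2\le\beta Mz\cdot z$. So $\nabla\theta\in L^2$, $g\in\mathcal V$, and $g_j\to g$ by Lemma 3(b).

From the definition of $\mathcal H$ we have $f_j=\chi_jf+\psi_j$, where
$$\psi_j=-\frac2j\,\nabla\chi\cdot\nabla\theta+g\Big(\frac{n+1}j\,y\cdot\nabla\chi-\frac1{j^2}\operatorname{tr}(M\nabla^2\chi)\Big)$$
and the derivatives of $\chi$ are evaluated at $y/j$. On $\Omega_j$, $\beta$ is comparable to $j^2$. Lemma 3(a) therefore gives
$$\sqrt\beta\,|\psi_j|\le C\big(|\nabla\theta|+\sqrt\beta|g|\big)\mathbf 1_{\Omega_j},\qquad |D\psi_j|\le C\Big(\frac{w|\nabla^2\theta|}{\sqrt\beta}+|\nabla\theta|+\sqrt\beta|g|\Big)\mathbf 1_{\Omega_j}.$$
It remains only to show that $w|\nabla^2\theta|/\sqrt\beta\in L^2$.

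Let a subscript $j$ mark the quantities associated with $g_j$. By (3.4) and (3.6),
$$\langle T_j^2/\beta\rangle\le\langle A_j\rangle\le C\langle\beta(f_j^2+g_j^2)\rangle\le C .$$
The fields $\nabla\theta_j$ are bounded in $L^2$. By (2.4), so are the functions $w\Delta\theta_j/\sqrt\beta$.

The weight $\mu=w^{2-n}/\beta$ satisfies $|\nabla\mu|\le C\mu\sqrt\beta/w$. Integration by parts gives
$$\int\mu|\nabla^2\theta_j|^2=\int\mu(\Delta\theta_j)^2+\int\big(\Delta\theta_j\nabla\theta_j-\nabla^2\theta_j\nabla\theta_j\big)\cdot\nabla\mu .$$
By Young's inequality the left side is bounded. Fatou's lemma completes the proof. ∎

## 6. Morse index and nondegeneracy

We now prove (2.2). Suppose instead that $\lambda_1=n-\varepsilon$ with $0\le\varepsilon<n$. Let $f\ne0$ be a corresponding eigenfunction. Then $\langle f\rangle=0$ and $Q(f)=-\varepsilon\langle f^2\rangle$. Also
$$Q(h)\ge-\varepsilon\langle h^2\rangle-n\langle h\rangle^2\qquad(h\in\mathcal V). \tag{6.1}$$
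Take $g,g_j,f_j$ from Lemma 8, and $m,\gamma,g^\circ,g'$ from Lemma 7.

By (6.1), (3.5) and (3.4),
$$\kappa Q(s_j)\ge-\varepsilon\langle f_j^2\rangle+\varepsilon n\langle f_jg_j\rangle+\frac\varepsilon n\langle t_j\rangle^2-\kappa n\langle f_j\rangle^2 .$$
Here $\langle t_j\rangle=n\langle g_j\rangle+(\kappa-1)\langle f_j\rangle\to nm$.

Put $\alpha=\liminf\langle A_j\rangle$. By (3.8), $\alpha\ge\ell(g)^2/b$. Passing to the limit in (3.7) and (3.8), we get
$$0\ge2n\Big(Q(g)+\frac{\ell(g)^2}b\Big)+2(n-1)\Big(\alpha-\frac{\ell(g)^2}b\Big)+2\Big(\frac1\sigma-\frac1b\Big)\ell(g)^2+\varepsilon n\big(\mathfrak h(g)+m^2\big). \tag{6.2}$$
The first bracket is unchanged when a multiple of $\varphi$ is added to $g$. Since $\langle g'\rangle=0$, (6.1) gives
$$Q(g)+\frac{\ell(g)^2}b\ge\frac{\ell(g')^2}b-\varepsilon\langle g'^2\rangle. \tag{6.3}$$

**Case $\varepsilon>0$.** By (4.1) and (2.6), $\sigma-b\le\frac\varepsilon nE(\varphi)=\frac{\varepsilon b}{n(n+1)}$. Also $\ell(g)=\gamma b+\ell(g')$. Using $r\ge\frac{n+1}{n+2}$ and $n>3$, we obtain
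$$2\Big(\frac1b-\frac1\sigma\Big)\ell(g)^2\le\frac{4\varepsilon}{n(n+1)}\Big(\gamma^2b+\frac{\ell(g')^2}b\Big)\le\frac{4\varepsilon m^2}{n+1}+\frac{\ell(g')^2}b .$$
Insert this and (6.3) in (6.2), discard the nonnegative terms, and divide by $\varepsilon$. By (5.2),
$$0\ge n\big(\mathfrak h(g)-2\langle g'^2\rangle\big)+\Big(n-\frac4{n+1}\Big)m^2\ge n(n-2)\langle(g^\circ)^2\rangle+\frac{n^2-n-4}{n+1}\,m^2 .$$
Since $n>3$, this forces $g=0$. That contradicts $f\ne0$.

**Case $\varepsilon=0$.** Every term of the sum in (4.1) is now nonpositive. If all of them vanished, then $(L+n)\varphi=\beta\varphi$ would be constant, contrary to Lemma 3(a). So $\sigma<b$.

Every term in (6.2) is therefore nonnegative, and we conclude that $\ell(g)=0$ and $\alpha=0$. By Fatou's lemma, $X\equiv0$.

It follows that $s$ is constant, $(L+n)g=0$ and $f=ng+\kappa s$. Since $g\in\mathcal V$, testing with $1$ gives $\langle g\rangle=0$. Then $\langle f\rangle=0$ gives $s=0$. Thus $\xi$ is a constant vector, and $g=\partial_\xi w/w$. We have $\xi\neq0$ because $f\neq0$.

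The condition $\langle\beta g^2\rangle<\infty$ now implies $\int(\partial_\xi u)^4/u^2<\infty$, that is, $\partial_\xi\sqrt u\in L^4(\Omega,dx)$. Hence, on almost every chord parallel to $\xi$, we have $u=O(\tau^{3/2})$ at distance $\tau$ from an endpoint.

On the other hand, convex functions are twice differentiable almost everywhere, by Alexandrov's theorem. So almost every such chord meets $\partial\Omega$ transversally at a point with an interior tangent ball. There Hopf's lemma gives $u\ge c\tau$, a contradiction.

Thus **every power-concave solution is nondegenerate and has Morse index one.**

## 7. Completion of the proof of Theorem 1

Write $d(x)=\operatorname{dist}(x,\partial\Omega)$ and $\hat u=u/\|u\|_\infty$. Let $\Lambda_1<\Lambda_2$ be the first two Dirichlet eigenvalues of $-\Delta$.

**Lemma 9.** *Fix $p_1\in(1,p_S)$. All solutions of (1.1) with $1<p\le p_1$ satisfy $\Lambda_1\le\|u\|_\infty^{p-1}\le C$ and $\hat u\le Cd$.*

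*Proof.* Testing with $u$ gives the lower bound.

Rescale $\hat u$ about a maximum point so that it becomes a solution $v\le1$ of $-\Delta v=v^p$. Let $\tau$ be the distance to a supporting hyperplane of the rescaled domain. Comparison with $2\tau-\tau^2/2$ in the slab $0<\tau<1$ shows that $v$ is at most twice the distance to the boundary. So it suffices to bound $\|u\|_\infty^{p-1}$.

If there were no bound, a subsequence of the rescaled solutions would converge to a bounded positive solution with an exponent in $[1,p_1]$. The limit would have zero boundary values, and its domain would be convex and contain an open cone. This domain is $\mathbb R^N$ or the epigraph of a convex function on $\mathbb R^{N-1}$.

Exponent $1$ is impossible, because the domain contains arbitrarily large balls. For exponents in $(1,p_S)$ there is no such solution on $\mathbb R^N$ by [12], and none on an entire convex epigraph by [11, Theorem 1.4]. ∎

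For a solution $u$ put $v=\frac2{p-1}\big(\hat u^{-(p-1)/2}-1\big)$. Note that $v\ge-\log\hat u$.

**Lemma 10.** *Let $u_j$ solve (1.1) with exponents $p_j\in(1,p_1]$. Suppose that $v_j$ converges in $C^2_{\rm loc}(\Omega)$ to a function with positive definite Hessian. Then $u_j$ is power-concave for large $j$.*

*Proof.* Choose $k$ with $k^2>p_j\|u_j\|_\infty^{p_j-1}$ for all $j$, and put $\delta=\pi/(4k)$.

The tangent planes of $v_j$ at points of $\{d\ge\delta\}$ are uniformly bounded on $\Omega$. Since $v_j\ge-\log(Cd)$, they lie below $v_j$ outside a fixed compact convex set $\{d\ge\delta'\}$ with $0<\delta'<\delta$. On that set $v_j$ is convex for large $j$. Hence, for large $j$, the function $v_j$ coincides with its convex envelope on $\{d\ge\delta\}$.

Fix such a $j$ and drop the index. Define $w$ as in Section 2, let $\tilde w$ be its convex envelope, and let $\tilde u$ be the function related to $\tilde w$ as $u$ is to $w$. Negative powers of $d$ are convex, so $u\le\tilde u\le\|u\|_\infty\min(1,Cd)$. Thus $h=\tilde u-u\ge0$ is continuous on $\overline\Omega$, and it vanishes on $\partial\Omega$ and on $\{d\ge\delta\}$.

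Suppose that $h\not\equiv0$. Then $h/\sin(kd+\pi/4)$ has a positive maximum $c$ over $\{d\le\delta\}$, at a point $x$ with $0<d(x)<\delta$.

Since $w\to\infty$ at $\partial\Omega$, a supporting plane of $\tilde w$ at $x$ touches $w$ at points $x_i\in\Omega$ such that
$$x=\sum\mu_ix_i,\qquad \tilde w(x)=\sum\mu_iw(x_i),\qquad \mu_i>0,\qquad\sum\mu_i=1.$$
The gradients $\nabla w(x_i)$ coincide. For small $\zeta$ put
$$\bar w(x+\zeta)=\sum\mu_i\,w\Big(x_i+\frac{w(x_i)}{\tilde w(x)}\,\zeta\Big).$$
Then $\bar w\ge\tilde w$, with equality at $x$. Direct differentiation shows that $\bar w$ satisfies (2.1) at $x$. The corresponding function $\bar u$ therefore touches $\tilde u$ from below at $x$, and $-\Delta\bar u(x)=\tilde u(x)^p$.

Let $\tau\ge d$ be the distance to a supporting hyperplane at a boundary point nearest to $x$. The function $\bar u-u-c\sin(k\tau+\pi/4)$ has a local maximum at $x$. But its Laplacian there equals $k^2h-(\tilde u^p-u^p)>0$, a contradiction. So $w=\tilde w$. ∎

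Let $\mathcal P$ be the set of all pairs $(p,u)$ solving (1.1) with $1<p<p_S$. Let $\mathcal C\subset\mathcal P$ be the subset of power-concave ones. The set $\mathcal C$ is closed in $\mathcal P$. It is also open, by Lemma 10 and the strict convexity shown in Section 2.

By Section 6, the implicit function theorem applies at every point of $\mathcal C$ to the $C^1$ map
$$(p,u)\mapsto u-(-\Delta)^{-1}u_+^p,$$
acting on continuous functions that vanish on $\partial\Omega$. So the projection $\mathcal C\to(1,p_S)$ is a local homeomorphism with $C^1$ local inverses. By Lemma 9 it is proper. Hence all its fibres have the same finite cardinality. We show that this cardinality is one, by the standard argument near $p=1$.

Solutions exist for every $p\in(1,p_S)$, by minimizing the Sobolev quotient. Take any solutions $u_j$ with $p_j\to1$. Lemma 9 implies that $\|u_j\|_\infty^{p_j-1}\to\Lambda_1$ and that $\hat u_j$ converges to the normalized first eigenfunction $\phi_1$. So $v_j\to-\log\phi_1$ in $C^2_{\rm loc}$. This limit is convex by [5], and its Hessian is positive definite by the argument of Section 2. By Lemma 10, all solutions with $p$ near $1$ are power-concave.

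Suppose that there were two solutions $u_j\ne u_j'$ with exponents $p_j\to1$. Since
$$\int u_ju_j'\big(u_j^{p_j-1}-(u_j')^{p_j-1}\big)=0,$$
their difference changes sign. It lies in the kernel of $-\Delta-c_j$, where $c_j\to\Lambda_1$ boundedly and pointwise. The second eigenvalue of this operator is therefore nonpositive. But it tends to $\Lambda_2-\Lambda_1>0$, a contradiction.

So each fibre is a single point. This proves (a) and (c), and Section 6 gives (b). ∎

## 8. Proof of Theorem 2

By [11, Theorem 1.1], problem (1.2) has a solution $u_0$ such that $v=-\log u_0$ has a positive definite Hessian $H$. Put
$$L_0=u_0^{-2}\operatorname{div}(u_0^2\nabla\,\cdot)=\Delta-2\nabla v\cdot\nabla .$$
Then
$$\Delta v=|\nabla v|^2-2v,\qquad L_0H=2H^2-2H. \tag{8.1}$$

Choose a smooth function $\zeta$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. The cutoffs $\zeta(ju_0)$ satisfy $\int u_0^2|\nabla\zeta(ju_0)|^2\to0$. Hence Lemma 3(c) holds for $L_0$. By truncation, it also follows that $C_c^\infty$ is dense in $\mathcal W=W^{1,2}(\Omega,u_0^2dx)$.

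For $\psi\in C_c^\infty$,
$$\int|\nabla(u_0\psi)|^2=\int u_0^2\big(|\nabla\psi|^2+\psi^2\log u_0^2\big)\le C\|\psi\|_{\mathcal W}^2 .$$
Therefore $u_0\mathcal W\subset H_0^1(\Omega)$.

*Step 1: $H\ge I$.* Fix a unit vector $e$ and put $q=e\cdot H^{-1}e$. Formula (4.2), applied with $L_0$ and $H$, together with (8.1) and Cauchy–Schwarz, gives
$$L_0q\ge2(q-1)+2|\nabla q|^2/q .$$
So $L_0(-1/q)>0$ on $\{q>1\}$. The bounded subsolution $(1-1/q)_+$ is constant, and the strict inequality forces this constant to be zero. Thus $H\ge I$.

*Step 2: regularity of the quotient.* Let $u$ be any solution of (1.2) and put $h=u/u_0$. Then
$$-L_0h=F:=h\log h^2 .$$
Convexity gives $|v|\le C(1+|\nabla v|)$. Testing the first equation in (8.1) with $\psi^2$ therefore yields $\int\psi^2|\nabla v|^2\le C\|\psi\|_{H^1}^2$ for $\psi\in H_0^1$. Since $u_0\nabla h=\nabla u+u\nabla v$ and $u_0F=2u(\log u+v)$, we get $h\in\mathcal W$ and $F\in L^2(u_0^2dx)$.

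On the smooth convex domain $\{v<j\}$, let $h_j$ solve $h_j-L_0h_j=h+F$ with the homogeneous Neumann condition. The functions $h_j$, $\nabla h_j$ and $L_0h_j$ are bounded in $L^2(u_0^2dx)$. In the integrated Bochner formula, both the term containing $H$ and the boundary term are nonnegative. Hence
$$\int_{\{v<j\}}u_0^2|\nabla^2h_j|^2\le\int_{\{v<j\}}u_0^2(L_0h_j)^2\le C .$$
A local weak limit $h_\infty$ lies in $\mathcal W$ and satisfies $(1-L_0)(h_\infty-h)=0$. By density of $C_c^\infty$, $h_\infty=h$. So the components of $\nabla h$ lie in $\mathcal W$, and $G=u_0\nabla h\in H_0^1(\Omega;\mathbb R^N)$.

*Step 3: rigidity.* Put $\Phi=\nabla\log h=G/u$. Differentiating the equation for $h$ gives $\Delta G+(\log u^2)G=2(H-I)G$. Equivalently,
$$\operatorname{div}(u^2\nabla\Phi)=2u^2(H-I)\Phi .$$
Let $\eta_j$ be a cutoff that vanishes for $d\le1/j$, equals $1$ for $d\ge2/j$, and satisfies $|\nabla\eta_j|\le Cj$. Testing with $\eta_j^2\Phi$ gives
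$$\int\eta_j^2u^2\big(|\nabla\Phi|^2+4(H-I)\Phi\cdot\Phi\big)\le4\int|\nabla\eta_j|^2|G|^2 .$$
The right side tends to zero, because $G/d\in L^2(dx)$ by Hardy's inequality. By Step 1, $\Phi$ is constant and $H\Phi=\Phi$.

If $\Phi\ne0$, then $v$ is a quadratic polynomial along every chord parallel to $\Phi$. This is impossible, since $v\to\infty$ at $\partial\Omega$. So $h$ is constant, and its equation gives $h=1$. Thus $u=u_0$. ∎
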